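# Modules over algebraic cobordism without descent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elmanto, Hoyois, Khan, Sosnilo and Yakerson identified MGL-modules with $\mathbf P^1$-spectra of $\mathbf A^1$-invariant Nisnevich sheaves with finite syntomic transfers. We show that the topology becomes superfluous once quasi-smooth transfers of nonzero virtual dimension are admitted. Over any scheme, an MGL-module is the same as a graded $\mathbf A^1$-invariant *presheaf* with such transfers that satisfies Bass's fundamental theorem. Every class of transfers between closed immersions and projective morphisms gives the same ∞-category, and the theorem extends to quotient stacks by linearly reductive groups. We also compute the MGL-cohomology of every scheme with an ample line bundle, integrally and in all bidegrees, from moduli of projective quasi-smooth derived schemes and without sheafification.

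## 1. Introduction

We prove two theorems about Voevodsky's algebraic cobordism spectrum MGL:

- a description of MGL-modules, over schemes and over quotient stacks, that involves no Grothendieck topology;
- a global formula, over an arbitrary base, for the cohomology theories represented by MGL and by other Thom spectra of any rank.

They are stated in §1.1 and §1.2. Both rest on the fact that, in the presence of quasi-smooth transfers, Bass's fundamental theorem implies Nisnevich descent.

### 1.1. Modules over algebraic cobordism

For every scheme $S$, Elmanto, Hoyois, Khan, Sosnilo and Yakerson [EHKSY, Theorem 4.1.3] construct an equivalence
$$\mathrm{Mod}_{\mathrm{MGL}}(\mathbf{SH}(S))\simeq \mathbf{SH}^{\mathrm{fsyn}}(S).$$
The right-hand side is obtained from presheaves with finite syntomic transfers by imposing Nisnevich descent and $\mathbf A^1$-invariance and then inverting $\mathbf P^1$.

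Call a scheme *ample* if it is quasi-compact and carries an ample line bundle. Let $\mathrm{Sm}_S$ be the category of ample schemes that are smooth over $S$. A class $\mathcal P$ of projective quasi-smooth morphisms of derived schemes is *admissible* if it contains the quasi-smooth closed immersions and is stable under composition and base change. The main examples are the closed immersions, the finite morphisms, and all projective morphisms.

A presheaf with $\mathcal P$-transfers consists of spectra $F^n(X)$, for $X\in\mathrm{Sm}_S$ and $n\in\mathbf Z$, with $F^n(\varnothing)=0$. A span $X\leftarrow Z\to Y$ whose left leg lies in $\mathcal P$ and has virtual dimension $d$ acts coherently by a map $F^n(Y)\to F^{n-d}(X)$.

**Theorem A** (Theorems 5.1.1 and 5.2.1). *Let $S$ be any scheme and $\mathcal P$ any admissible class. Then $\mathrm{Mod}_{\mathrm{MGL}}(\mathbf{SH}(S))$ is equivalent to the ∞-category of $\mathbf A^1$-invariant presheaves with $\mathcal P$-transfers for which*
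$$F^{n-1}(X)\xrightarrow{\,0_*\,}F^n(X\times\mathbf A^1)\longrightarrow F^n(X\times\mathbf G_m)\tag{1.1.1}$$
*is always a fiber sequence. If $\mathcal P$ consists of all projective quasi-smooth morphisms, this condition is equivalent to Zariski descent, and also to Nisnevich descent.*

Condition (1.1.1) takes the place of $\mathbf P^1$-stabilization. So stabilization makes descent redundant, and with projective transfers descent also makes stabilization redundant.

We prove Theorem A equivariantly, for the genuine motivic spectra of [Hoy17]. This covers finite groups of invertible order, diagonalizable groups, and reductive groups in characteristic zero. If the grading by integers is replaced by a grading by K-theory, the same description holds for $\mathbf{SH}(S)$ itself (Theorem 4.3.1).

Two examples in §5.3 delimit the theorem. Descent is not automatic with finite syntomic transfers alone, and it is not automatic on non-separated schemes.

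### 1.2. Global models of motivic Thom spectra

Consider the simplicial space of projective quasi-smooth derived schemes of virtual dimension $-q$ over $X\times\Delta^\bullet$. Its realization is an $\mathcal E_\infty$-space under disjoint union. Let $\mathrm{Cob}^q(X)$ be the associated connective spectrum.

**Theorem B** (Corollary 4.4.3). *For every ample scheme $X$ and all $p,q\in\mathbf Z$,*
$$\mathrm{MGL}^{p,q}(X)\cong\operatorname*{colim}_n\ \pi_{2q-p+n}\,\mathrm{Cob}^{q+n}(X_+\wedge\mathbf G_m^{\wedge n}).$$
*The same holds with finite in place of projective morphisms.*

The scheme $X$ may be singular, non-noetherian, or of mixed characteristic. For comparison, [EHKSY, Corollary 3.4.2] describes $\Omega^\infty_{\mathbf T}\Sigma^q_{\mathbf T}\mathrm{MGL}$ as a sheafification, for $q\ge0$ and over bases pro-smooth over a field. A global description valid for all $q$ is asked for in [EHKSY, §1.5]. Theorem 4.4.2 gives the corresponding formula for Thom spectra of arbitrary rank, including MSL and the sphere.

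We do not treat non-projective proper morphisms, and we do not show that the colimit over $n$ stabilizes over a field. Thus [EHKSY, Question 3.3.16] is not settled here in its literal form.

### 1.3. Analogy with K-theory

Thomason and Trobaugh [TT] proved that Bass's construction turns connective K-theory into a Nisnevich sheaf. Their proof extends perfect complexes from open subschemes. We show that, for $\mathbf A^1$-invariant theories, Gysin maps suffice.

Here is the idea for the standard cover of $\mathbf P^r$. Let $c$ be the cofiber of the map from the Čech nerve to $\mathbf P^r$, and let $W=\mathcal O(-1)^{r+1}$. Since $W$ embeds in a trivial bundle by the homogeneous coordinates, (1.1.1) forces its Euler class to be split surjective on $c$. Since $W$ surjects onto $\mathcal O$, this Euler class is zero. Hence $c=0$.

### 1.4. Related work

Twisted correspondences and their relation to Thom spectra come from [EHKSY], whose overall plan we follow. The closest later work is by Zhang [Zha, Theorem C]. He identifies non-$\mathbf A^1$-invariant motivic spectra with Nisnevich sheaves on twisted finite quasi-smooth correspondences that satisfy the projective bundle formula for $\mathbf P^1$, and he recovers $\mathbf{SH}(S)$ by $\mathbf A^1$-localization. For the trivial group, for finite transfers, and with Nisnevich descent *imposed*, our equivalences are therefore essentially contained in these two papers. What is new is the removal of descent, the independence of $\mathcal P$, the equivariant case, and the global formula.

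Druzhinin and Sosnilo [DS] showed that, with framed transfers, the Nisnevich topology can be replaced by the Zariski topology over a field, and by an intermediate topology over suitable noetherian bases. Our proof of étale excision is in the spirit of their work and of [GP]. Kato [Kat] characterizes MGL by means of spans, assuming excision and Thom isomorphisms. Gysin maps and their coherence are studied in [DJK], [Tan] and [DFJ]. Our arguments use neither these nor the framed reconstruction theorem [Hoy21].

In bidegrees $(2q,q)$ and characteristic zero, presentations of MGL-cohomology of smooth varieties by geometric cycles are due to Levine [Lev] and Lowrey–Schürg [LS]. See [JS] for recent extensions based on [BHop] and resolution of singularities. The abstract Bass construction of §2.2 follows [Cis] and [Hoy20].

### 1.5. Conventions and notation

Fix a commutative ring $k$ and a flat, finitely presented, affine group scheme $G$ over $k$. We assume that $G$ is linearly reductive, meaning that taking invariants is exact. A *representation* is a $G$-vector bundle on $\operatorname{Spec}k$. We fix representations $V_1,V_2,\dots$, each occurring infinitely often, such that every $G$-module is a quotient of a sum of $V_i$'s. We put $V_{\le n}=V_1\oplus\dots\oplus V_n$.

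From now on **all schemes, morphisms, subschemes, functions, vector bundles and K-theory spaces are $G$-equivariant over $k$**. The base scheme $S$ is arbitrary. For Theorems A and B, take $k=\mathbf Z$, $G=1$ and $V_i=\mathbf A^1$. The standard facts we need about affine $G$-schemes are collected in Appendix A.

An *affine bundle* is a torsor under a vector bundle. Motivic spaces are presheaves on $\mathrm{Sm}_S$ that satisfy Nisnevich excision and invert affine bundles. Inverting the representation spheres in pointed motivic spaces gives $\mathbf{SH}(S)$. For $G=1$ this is the usual ∞-category, and for quasi-projective $S$ it is that of [Hoy17, §6].

The class of a vector bundle in K-theory is that of its sheaf of linear forms. We write $\mathbf P(V)$ for the scheme of lines in $V$. Fiber products and zero loci are derived. Finally, $\mathrm{dSch}_S$ denotes the qcqs derived schemes locally of finite presentation over $S$.

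## 2. Presheaves with quasi-smooth transfers

In §2.1 we set up the ∞-categories of correspondences. In §2.2 we define Bass presheaves and give a formula for the localization onto them.

### 2.1. Twisted correspondences

We call $Z\to X$ *projective* if it lifts to a finite morphism $Z\to X\times\mathbf P(V)$ for some representation $V$. For ample $X$ this is the usual notion. The admissible classes of closed immersions, finite morphisms and projective morphisms are denoted by $\mathrm{cl}$, $\mathrm{fin}$ and $\mathrm{proj}$.

Let $\mathcal P$ be admissible. Let $\Lambda$ be either K-theory or the sheaf $\mathbf Z$ of locally constant integers. A perfect complex has a class in $\Lambda$, which in the second case is its rank.

There is an ∞-category $\overline{\mathcal C}{}^{\mathcal P}_\Lambda(S)$ with objects $X\langle\eta\rangle$, for $X\in\mathrm{dSch}_S$ and $\eta\in\Lambda(X)$. A morphism $X\langle\eta\rangle\to Y\langle\xi\rangle$ consists of
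$$X\xleftarrow{f}Z\xrightarrow{g}Y,\qquad f\in\mathcal P,\qquad g^*\xi\simeq f^*\eta-\mathcal L_f\ \text{ in }\Lambda(Z).$$
For $\Lambda=K$ it is constructed in [EHKSY, Appendix B], with the opposite sign for twists. That construction uses only perfect complexes and the cotangent complex, so it applies equivariantly. For $\Lambda=\mathbf Z$ the last datum is merely a condition on virtual dimensions.

Let $\mathcal C^{\mathcal P}_\Lambda(S)$ be the full subcategory with $X\in\mathrm{Sm}_S$. We omit decorations when possible and write $X$ for $X\langle0\rangle$.

Products make $\mathcal C(k)$ symmetric monoidal, and it acts on $\mathcal C(S)$ and $\overline{\mathcal C}(S)$. If $S$ is ample, then $\mathcal C(S)$ is itself symmetric monoidal, and the objects $\langle\xi\rangle=S\langle\xi\rangle$ are invertible. The following *structural functors* are compatible with these actions:

- base change between ample schemes;
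- the forgetful functor $\mathcal C(Y)\to\mathcal C(S)$ for $Y\in\mathrm{Sm}_S$;
- enlarging $\mathcal P$;
- taking ranks.

The empty scheme is a zero object, so presheaves of spaces with $F(\varnothing)=*$ are canonically pointed. Let $\mathcal H(S)$ be the stable ∞-category of presheaves of spectra on $\mathcal C(S)$ with $F(\varnothing)=0$ and $F\simeq F(\mathbf A^1\otimes-)$. Its colimits are computed objectwise, and Day convolution extends the tensor products to it. We regard a pointed presheaf $F$ as the object $|\Sigma^\infty F(\Delta^\bullet\otimes-)|$ of $\mathcal H(S)$.

For $Y\in\overline{\mathcal C}(S)$, let $h(Y)$ be the presheaf it represents on $\mathcal C(S)$. More generally, let $B$ be a presheaf on $\mathrm{dSch}_S$ with $B(\varnothing)=*$, and let $\beta\colon B\to\Lambda$ be a map. Put
$$h(\beta)=\operatorname*{colim}_{Y,\ b\in B(Y)}h(Y\langle\beta(b)\rangle).\tag{2.1.1}$$
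A point of $h(\beta)(X\langle\eta\rangle)$ is a morphism $f\colon Z\to X$ in $\mathcal P$ together with a lift of $f^*\eta-\mathcal L_f$ to $B(Z)$. We write $h(B)$ when $\beta=0$.

A *sieve* on $X\in\mathrm{Sm}_S$ will always mean a subpresheaf $R\subset X$ on $\mathrm{dSch}_S$ generated by a nonempty family of smooth morphisms in $\mathrm{Sm}_S$. Then $h(R)\subset h(X)$ consists of the spans whose right leg lies in $R$. It is also the colimit of the Čech nerve of the family. Put $X/R=h(X)/h(R)$.

The Čech description shows that $h(R)\otimes h(R')=h(R\times R')$. A union of two sieves is their pushout over the intersection. Therefore
$$X/R\otimes X'/R'\simeq (X\times X')/(R\times X'\cup X\times R').\tag{2.1.2}$$

A correspondence $X\xleftarrow fZ\xrightarrow gY$ from $X$ to $Y\langle\xi\rangle$ with $f^{-1}R\subset g^{-1}R'$ induces a map
$$X/R\to (Y/R')\langle\xi\rangle.$$
This involves no choices, since $h(R')\to h(Y)$ is a monomorphism. For a closed immersion $Y\to X$ in $\mathrm{Sm}_S$ with normal bundle $N$, the correspondence $X\leftarrow Y=Y$ is the *Gysin map* $X\to Y\langle N\rangle$.

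### 2.2. The Bass construction

For a representation $V$, let
$$Q_V=\{(v,\varphi)\in V\times V^\vee:\varphi(v)=1\}.$$
This scheme is affine, and it is an affine bundle over $V-0$. For $V=\mathbf A^1$ it is $\mathbf G_m$. Let $V^\circ\subset V$ be the sieve generated by $Q_V$, and put $T^V=V/V^\circ$.

The pullback of $Q_V\to V^\circ$ to any scheme is an affine bundle with a section. Hence this map is an $\mathbf A^1$-equivalence, and $T^V\simeq\operatorname{cofib}(Q_V\to V)$ in $\mathcal H(k)$. In particular $\underline{\mathrm{Hom}}(T^V,-)$ preserves colimits.

The Gysin map of the origin gives
$$\tau_V\colon T^V\to\langle V\rangle,\qquad\text{or equivalently}\qquad t_V\colon I_V=T^V\langle-V\rangle\to\mathbf 1 .$$
Let $V_{\le n}^*\subset V_{\le n}$ be the union of the preimages of the sieves $V_i^\circ$. By (2.1.2), the product of the $\tau_{V_i}$ is the Gysin map
$$\tau_n\colon T_n=V_{\le n}/V_{\le n}^*\to\langle V_{\le n}\rangle .$$

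**Definition 2.2.1.** An object $F\in\mathcal H(S)$ is a *Bass presheaf* if $F\to\underline{\mathrm{Hom}}(I_{V_i},F)$ is an equivalence for all $i$. We denote the full subcategory of Bass presheaves by $\mathcal D(S)=\mathcal D^{\mathcal P}_\Lambda(S)$. It is closed under limits and colimits.

Explicitly, for $V=V_i$ we require fiber sequences
$$F(X\langle\xi+V\rangle)\to F((X\times V)\langle\xi\rangle)\to F((X\times Q_V)\langle\xi\rangle).$$
For $V=\mathbf A^1$ and $F^n(X)=F(X\langle-n\rangle)$, this is (1.1.1).

**Lemma 2.2.2.** *Let $C_V$ be the cofiber of $t_V$. Then $t_V\otimes t_V\otimes C_V$ is null in $\mathcal H(k)$.*

*Proof.* We drop the subscripts. The equation $sx=(1-s)y$ cuts out a subscheme $H\subset V\times V\times\mathbf A^1$ with normal bundle $V$. On $H$ put $v=x+y$, so that $x=(1-s)v$ and $y=sv$. If $x$ or $y$ lies in $V^\circ$, then so does $v$. Thus $H$, with the map $v$, defines a homotopy
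$$\mathbf A^1\otimes T^V\otimes T^V\to T^V\langle V\rangle.$$
Up to an automorphism of $\langle V\rangle$, its two ends are $T^V\otimes\tau$ and $\tau\otimes T^V$. So $t\otimes I$ factors through $I\otimes t$.

Consider the cofiber sequence $I\xrightarrow t\mathbf 1\xrightarrow qC\xrightarrow\partial\Sigma I$. We have $(t\otimes C)(I\otimes q)=qt=0$, so $t\otimes C=a\circ(I\otimes\partial)$ for some $a$. By the first paragraph,
$$\partial\circ(t\otimes C)=\Sigma(t\otimes I)\circ(I\otimes\partial)=0.$$
Hence $t\otimes t\otimes C=a\circ\big(I\otimes(\partial\circ(t\otimes C))\big)=0$. ∎

Call $N\in\mathcal H(S)$ *negligible* if $t_{V_i}\otimes t_{V_i}\otimes N$ is null for some $i$.

**Proposition 2.2.3.**

(i) *The inclusion $\mathcal D(S)\subset\mathcal H(S)$ has the left adjoint*
$$LF=\operatorname*{colim}_n\underline{\mathrm{Hom}}(T_n,F\langle V_{\le n}\rangle).$$

(ii) *The kernel of $L$ is the localizing subcategory generated by the negligible objects. In particular, $L$ is compatible with tensor products.*

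(iii) *$L$ commutes with restriction along the structural functors.*

*Proof.* The $n$th term of the colimit is $\underline{\mathrm{Hom}}(I_{V_1}\otimes\dots\otimes I_{V_n},F)$, and the transition maps are induced by the $t_{V_n}$. Each $V_i$ recurs infinitely often, so Lemma 2.2.2 gives $\underline{\mathrm{Hom}}(C_{V_i},LF)=0$. Thus $LF$ is Bass.

The fiber of $F\to LF$ is a colimit of finite extensions of objects $\underline{\mathrm{Hom}}(C_{V_i},F')$. These are negligible by the same lemma. If $N$ is negligible and $E$ is Bass, then $\mathrm{map}(N,E)\to\mathrm{map}(I_{V_i}^{\otimes2}\otimes N,E)$ is both null and invertible, so $\mathrm{map}(N,E)=0$. This proves (i) and (ii).

Restriction commutes with colimits and with $\underline{\mathrm{Hom}}(I_V,-)$, which gives (iii). ∎

By (iii), the structural functors induce colimit-preserving functors between the ∞-categories $\mathcal D$. In particular, an equivalence proved in $\mathcal D(Y)$ for $Y\in\mathrm{Sm}_S$ remains one in $\mathcal D(S)$, after any twist by $\Lambda(Y)$.

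## 3. Descent

This section proves that Bass presheaves are motivic sheaves. The criterion of §3.1 is applied to affine bundles and open covers in §3.2. Nisnevich squares are treated in §3.3 and Thom isomorphisms in §3.4. Only transfers along closed immersions are used.

### 3.1. A vanishing criterion

Let $Y$ be ample. Call a sieve $R$ on $Y$ an *$L$-cover* if $Y/R=0$ in $\mathcal D(Y)$. If $R$ is generated by a single morphism $J\to Y$, then the unit of $\mathcal D(Y)$ is the colimit of the Čech nerve of $J$. In that case $J\otimes-$ is conservative on $\mathcal D(Y)$.

**Proposition 3.1.1.** *Let $W\subset V_{\le n}\times Y$ be a subbundle, let $W^*\subset W$ be the pullback of $V_{\le n}^*$, and let $R$ be a sieve on $Y$. Suppose that:*

1. *the projection $W\to Y$ carries $W^*$ into $R$;*
2. *there is a surjection of vector bundles $\lambda\colon W\to\mathbf A^1_Y$.*

*Then $R$ is an $L$-cover.*

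*Proof.* Put $c=Y/R$ and $V=V_{\le n}\times Y$. Let $g\colon W\to\langle W\rangle$ be the Gysin map of the zero section. The equivalence $\tau_n$ of $\mathcal D(Y)$ is a composite of two Gysin maps
$$V/V^*\longrightarrow (W/W^*)\langle V/W\rangle\longrightarrow\langle V\rangle .$$
Hence $W/W^*\to\langle W\rangle$ has a section. By (1) and (2.1.2), the map $W\otimes c\to W/W^*\otimes c$ is an equivalence. So $g\otimes c$ has a section.

On the other hand, let $W_0=\ker\lambda$. Then $g$ factors through the Gysin map $W\to W_0\langle1\rangle$. The composite of this Gysin map with the $\mathbf A^1$-equivalence $W_0\langle1\rangle\to\langle1\rangle$ is
$$W\xrightarrow{\lambda}\mathbf A^1_Y\longrightarrow\langle1\rangle ,$$
where the second arrow is the Gysin map of the zero section. That arrow is null, because its restriction along the equivalence $1\colon Y\to\mathbf A^1_Y$ is the empty correspondence. So $g=0$, and therefore $c\langle W\rangle=0$. ∎

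### 3.2. Affine bundles and open covers

Every ample scheme $Y$ has a *Jouanolou device*, that is, an affine bundle $J\to Y$ with $J$ affine. The sieve $R_Y$ generated by $J$ contains every morphism from an affine derived scheme to $Y$ (Lemma A.1).

**Proposition 3.2.1.** *The sieve $R_Y$ is an $L$-cover.*

*Proof.* By Lemma A.1(iii), there is an affine morphism $f\colon Y\to\mathbf P(V)$. Let $\ell\subset V\times Y$ be the corresponding line subbundle, and put
$$W=\mathrm{Hom}(V,\ell)\subset\mathrm{End}(V)\times Y.$$
The trace $W\to\mathbf A^1_Y$ is surjective. Embed $\mathrm{End}(V)$ as a summand of some $V_{\le n}$.

The morphism $W-0\to V_{\le n}-0$ is affine. Indeed, it is a base change of $f$ followed by the closed immersion of the locus of rank one endomorphisms. The generators $Q_{V_i}\times\prod_{j\ne i}V_j$ of $V^*_{\le n}$ are affine and map to $V_{\le n}-0$. Their pullbacks to $W$ are therefore affine, so $W^*$ maps into $R_Y$. Now apply Proposition 3.1.1. ∎

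**Corollary 3.2.2.**

(i) *A map in $\mathcal H(S)$ that is an equivalence on all $X\langle\xi\rangle$ with $X$ affine is an $L$-equivalence. These objects generate $\mathcal D(S)$.*

(ii) *Every affine bundle over an ample scheme $Y$ is an equivalence in $\mathcal D(Y)$.*

*Proof.* A Bass presheaf satisfies $F(Y\langle\xi\rangle)\simeq\lim F(J^\bullet\langle\xi\rangle)$, where $J^\bullet$ is the Čech nerve of a Jouanolou device. All its terms are affine. Moreover, the values of $LF$ on affine schemes depend only on the values of $F$ on affine schemes. This proves (i).

For (ii), we may tensor with $J$. The affine bundle then acquires a section and becomes a vector bundle. ∎

**Proposition 3.2.3.** *Let $Y$ be ample and the union of two quasi-compact open subschemes $U_1$ and $U_2$. Then $U_1\sqcup_{U_1\cap U_2}U_2\to Y$ is an equivalence in $\mathcal D(Y)$.*

*Proof.* We must show that the sieve $R$ generated by $U_1$ and $U_2$ is an $L$-cover. After tensoring with $J$, we may assume that $Y$ is affine. By Lemma A.1(ii), there is a function $a$ with $Y_a\subset U_1$ and $Y_{1-a}\subset U_2$.

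Choose a vector $v$ spanning a trivial summand of some $V_{\le m}$. Choose $n$ so that $V_1,\dots,V_n$ contains two disjoint copies of the list $V_1,\dots,V_m$. Let $W$ be the trivial line subbundle of $V_{\le n}\times Y$ spanned by $(av,(1-a)v,0)$.

If a component of a multiple of this vector lies in $V_i^\circ$, then $a$ is invertible or $1-a$ is invertible. So Proposition 3.1.1 applies. ∎

### 3.3. Nisnevich squares

**Theorem 3.3.1.** *Let $Y'\to Y$ be an étale morphism of ample schemes that is an isomorphism over a finitely presented closed subscheme $Z$. Let $U=Y-Z$. Then $Y'/Y'_U\to Y/U$ is an equivalence in $\mathcal D(Y)$.*

*Proof.* Put $c=Y/U$, and let $d$ be the cofiber of the map in question, which is $Y'\otimes c\to c$.

*Reductions.* After tensoring with a Jouanolou device, we may assume that $Y$ is affine. Let $\mathfrak a$ be the ideal of $Z$. By Zariski's main theorem $Y'$ is quasi-affine, and $Z$ is closed in its affinization. By Lemma A.1(ii) and Proposition 3.2.3, we may replace $Y'$ by an affine neighborhood of $Z$.

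Choose a closed embedding $Y'\subset V_Y$ with $V=V_{\le n}$. The map $Z\to V$ extends to $Y$. After translating by this extension, $Z$ lies in the zero section, and we denote it by $0_Z$. The coordinate $v\colon Y'\to V$ now has coefficients in $\mathfrak a\mathcal O(Y')$. By exactness of invariants, it lifts to a morphism $\varphi\colon V_Y\to V$ with coefficients in $\mathfrak a\mathcal O(V_Y)$. Thus $v=\varphi(v)$ on $Y'$.

*A section.* Let $H\subset V_Y\times\mathbf A^1$ be the zero locus of $v-s\varphi(v)$, and let $O=V_Y-0_Z$. The part of $H$ over $Z$ is $0_Z\times\mathbf A^1$. So the correspondence $V_Y\times\mathbf A^1\leftarrow H\to Y$ defines a homotopy between two maps
$$\theta_0,\theta_1\colon V_Y/O\to c\langle V\rangle .$$
The equivalence $\tau_n\otimes c$ factors as $T_n\otimes c\to V_Y/O\xrightarrow{\theta_0}c\langle V\rangle$. Hence $\theta_0$ has a section, and so does $\theta_1$.

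The Jacobian determinant of $v-\varphi(v)$ equals $1$ along $0_Z$, so the fiber $H_1$ is étale over $Y$ near $0_Z$. The closed immersion $Y'\to H_1$ is therefore also open near $0_Z$. Choose an affine neighborhood $N$ of $0_Z$ in $V_Y$ on which $H_1$ and $Y'$ coincide.

By Proposition 3.2.3, the map $N/(N\cap O)\to V_Y/O$ is an equivalence. The restriction of $\theta_1$ along it factors through $(Y'/Y'_U)\langle V\rangle$. It follows that $c$ is a retract of $Y'\otimes c$.

*Conclusion.* Since $d\otimes U=0$, we have $d\simeq d\otimes c$. This is a retract of $d\otimes Y'\otimes c$. The diagonal $Y'\to Y'\times_YY'$ is an open immersion whose image contains the preimage of $Z$. So $d\otimes Y'=0$ by Proposition 3.2.3, and $d=0$. ∎

### 3.4. Thom isomorphisms

By Corollary 3.2.2 and Theorem 3.3.1, the functor $\mathrm{Sm}_S\to\mathcal D(S)$ extends to a colimit-preserving functor on pointed motivic spaces. It sends $V_i/(V_i-0)\simeq T^{V_i}$ to the invertible object $\langle V_i\rangle$. Every representation is a summand of some $V_{\le n}$, so all representation spheres become invertible. We obtain an adjunction
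$$\gamma^*\colon\mathbf{SH}(S)\rightleftarrows\mathcal D(S):\gamma_* .$$
The functor $\gamma^*$ is $\mathbf{SH}(k)$-linear, and it is symmetric monoidal if $S$ is ample.

For affine $Y\in\mathrm{Sm}_S$ we have $K(Y)=\mathrm{Vect}(Y)^{\mathrm{gp}}$ by Lemma A.2. Thus $E\mapsto E/(E-0)$ extends to the J-homomorphism $K(Y)\to\mathrm{Pic}(\mathbf{SH}(Y))$. Pushing forward to $S$ defines the Thom spectra $\mathrm{Th}_Y(\xi)\in\mathbf{SH}(S)$.

**Proposition 3.4.1.** *For affine $Y\in\mathrm{Sm}_S$ and $\xi\in K(Y)$, there is an equivalence $\gamma^*\mathrm{Th}_Y(\xi)\simeq Y\langle\xi\rangle$. It is natural in $(Y,\xi)$ and compatible with tensor products.*

*Proof.* The Gysin maps $\tau_E\colon E/(E-0)\to\langle E\rangle$ in $\mathcal D(Y)$ are natural in $Y$ and symmetric monoidal in $E$.

Choose $E'$ with $E\oplus E'\simeq V_{\le n}\times Y$. Then $\tau_E\otimes\tau_{E'}$ is an equivalence. The sources and targets of both factors are invertible, so $\tau_E$ is an equivalence.

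Now pass to the group completion of $\mathrm{Vect}(Y)$ and push forward to $S$, as in the proof of [EHKSY, Theorem 3.2.1]. ∎

## 4. Geometric models of motivic Thom spectra

We compute the objects $Lh(\beta)$ in several steps:

- in §4.1 we reduce to transfers along closed immersions;
- in §4.2 we identify moduli of quasi-smooth closed subschemes with Thom spaces;
- in §4.3 we deduce that $\mathcal D_K(S)\simeq\mathbf{SH}(S)$;
- in §4.4 we pass to general tangential structures.

### 4.1. Changing the class of transfers

**Theorem 4.1.1.** *For every admissible $\mathcal P$ and every $\beta\colon B\to\Lambda$, the map $h^{\mathrm{cl}}(\beta)\to h^{\mathcal P}(\beta)$ is an $L$-equivalence of presheaves on $\mathcal C^{\mathrm{cl}}(S)$.*

*Proof.* By (2.1.1), it suffices to treat $\iota\colon h^{\mathrm{cl}}(Y)\to h^{\mathcal P}(Y)$ for an object $Y\in\overline{\mathcal C}(S)$. We suppress its twist. All presheaves and tensor products below are taken on $\mathcal C^{\mathrm{cl}}$.

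*Step 1: the case $\mathcal P\subset\mathrm{fin}$.* For a representation $V$, let $E_V\subset h^{\mathcal P}(V\otimes Y)$ consist of the spans $X\leftarrow Z\to V\times Y$ for which $Z\to X\times V$ is a closed immersion. The zero section and the projection factor $\iota$ as
$$h^{\mathrm{cl}}(Y)\xrightarrow{i_V}E_V\xrightarrow{j_V}h^{\mathcal P}(Y).$$

We first show that $\operatorname{colim}_nE_{V_{\le n}}\to h^{\mathcal P}(Y)$ is an $L$-equivalence. Its fiber over a span with $X$ affine is the colimit of the presheaves of embeddings of $Z$ in $X\times V_{\le n}$. One such embedding $e$ exists by Lemma A.1(i). Placing $e$ in later coordinates, the homotopies $(x,se)$ and $((1-s)x,e)$ contract each term of the colimit inside a later one. So the fibers are $\mathbf A^1$-contractible. By universality of colimits, the map is an $\mathbf A^1$-equivalence on affine schemes, and Corollary 3.2.2(i) applies.

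Next let $P=\mathbf P(V\oplus\mathbf A^1)$ and $S^V=\operatorname{cofib}(\mathbf P(V)\to P)$. The Gysin map of the origin, $\sigma\colon S^V\to\langle V\rangle$, is an $L$-equivalence, because
$$S^V\to P/(P-0)\leftarrow V/(V-0)$$
are motivic equivalences.

The graph of $V\subset P$ is closed in $P\times V$ and misses $\mathbf P(V)\times V$. It defines a map $S^V\otimes V\to\langle V\rangle$ extending $\sigma$, and hence a map
$$\kappa\colon S^V\otimes h^{\mathcal P}(V\otimes Y)\to h^{\mathcal P}(Y)\langle V\rangle .$$
The zero section $h^{\mathcal P}(Y)\to h^{\mathcal P}(V\otimes Y)$ is an $\mathbf A^1$-homotopy equivalence, and $\kappa$ restricts along it to $\sigma\otimes\mathrm{id}$.

The adjoint of $\kappa$ sends $X\leftarrow Z\to V\times Y$ to $P\times X\leftarrow Z\to Y$. For a span in $E_V$ the new left leg is a closed immersion, since $Z$ is finite over $X$. So $\kappa$ restricts to a map $S^V\otimes E_V\to h^{\mathrm{cl}}(Y)\langle V\rangle$. Inverting $\sigma$, we obtain
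$$r_V\colon LE_V\to Lh^{\mathrm{cl}}(Y),\qquad r_V\circ Li_V\simeq\mathrm{id},\qquad L\iota\circ r_V\simeq Lj_V .$$
We have shown that $Lh^{\mathcal P}(Y)$ is the objectwise filtered colimit of the $LE_{V_{\le n}}$. The first identity therefore makes $L\iota$ injective on homotopy groups of sections, and the second makes it surjective.

*Step 2: spans that are finite over a projective space.* Let $\mathcal P$ be arbitrary, and put $\mathcal F=\mathcal P\cap\mathrm{fin}$. For $P=\mathbf P(V)$, let $F_P(Y)\subset h^{\mathcal P}(P\otimes Y)$ consist of the spans for which $Z\to X\times P$ is finite. We claim that
$$h^{\mathcal F}(P\otimes Y)\to F_P(Y)\tag{4.1.2}$$
is an $L$-equivalence.

Let $R=R_P$ be the sieve generated by a Jouanolou device $J\to P$. Let $F_R\subset F_P(Y)$ consist of the spans for which $Z\to P$ lies in $R$. For such a span $Z$ is finite over $X\times J$. It is then affine and proper over $X$, hence finite. So $F_R\subset h^{\mathcal F}(P\otimes Y)$, with equality on affine $X$. By Corollary 3.2.2(i), it suffices to show that $L$ kills $N=F_P(Y)/F_R$.

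Let $A$ be the restriction of $P/R$ along the base change functor $\mathcal C^{\mathrm{cl}}(k)\to\mathcal C^{\mathrm{cl}}(P)$. By Propositions 3.2.1 and 2.2.3(iii), we have $LA=0$. Explicitly, $A(X_1)$ is the space of morphisms $a\colon X_1\otimes P\to\mathbf 1$ in $\mathcal C^{\mathrm{cl}}(k)$, modulo those whose support $Z_a$ maps into $R$.

Given such an $a$ and a point $b\colon X_2\to P\otimes Y$ of $F_P(Y)$, form the composite
$$X_1\otimes X_2\xrightarrow{b}X_1\otimes P\otimes Y\xrightarrow{\mathrm{diag}}X_1\otimes P\otimes P\otimes Y\xrightarrow{a}P\otimes Y .$$
Its support $Z_a\times_PZ_b$ is closed in $X_1\times Z_b$. So the composite lies in $F_P(Y)$, and it lies in $F_R$ if either $Z_a$ or $Z_b$ maps into $R$.

This construction is natural in $X_1$ and $X_2$, so it defines a map $A\otimes N\to N$. The projection $P\to\mathbf 1$ is a point of $A(\mathbf 1)$ that acts as the identity. Thus $N$ is a retract of $A\otimes N$, and $LN=0$.

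*Step 3: forgetting the projective space.* Let $P_n=\mathbf P(\mathrm{Sym}^{\le n}V_{\le n})$ and $M=\operatorname{colim}_nP_n$. Multiplication of polynomials makes $M$ a commutative monoid in smooth ind-schemes, and it pulls $\mathcal O(1)$ back to $\mathcal O(1,1)$.

For $Z\to X$ in $\mathcal P$, let $I\subset M(Z)$ consist of the maps for which $Z\to X\times P_n$ is finite. Equivalently, the pullback of $\mathcal O(1)$ is ample on the fibers of $Z\to X$. Hence $I$ is an ideal. It is nonempty because $Z\to X$ is projective.

The bar construction $I\otimes_{M(Z)}*$ is contractible. Indeed, multiplication by a point of $I$ induces the identity on it, and it also factors through $M(Z)\otimes_{M(Z)}*=*$.

The presheaves $\operatorname{colim}_nF_{P_n}(P_n^q\otimes Y)$ form a simplicial subobject of $h^{\mathcal P}(M\times M^q\times Y)$, where $M\times M^\bullet$ is the bar construction. Computing fibers over each span, we see that its realization is $h^{\mathcal P}(Y)$. It contains $h^{\mathcal F}(M\times M^\bullet\times Y)$, whose realization is $h^{\mathcal F}(Y)$. This inclusion is a levelwise $L$-equivalence by (4.1.2).

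So $h^{\mathcal F}(Y)\to h^{\mathcal P}(Y)$ is an $L$-equivalence. Step 1, applied to $\mathcal F$, finishes the proof. ∎

**Corollary 4.1.3.** *Restriction $\mathcal D^{\mathcal P}_\Lambda(S)\to\mathcal D^{\mathrm{cl}}_\Lambda(S)$ is an equivalence.*

*Proof.* It is conservative, preserves colimits, and commutes with $L$. By Theorem 4.1.1, the unit of the adjunction is an equivalence on generators. ∎

### 4.2. Thom spaces as moduli of subschemes

Let $E$ be a vector bundle on an affine scheme $Y\in\mathrm{Sm}_S$. For $X\in\mathrm{Sm}_S$, let $\mathcal Z(Y,E)(X)$ be the space of triples consisting of

- a quasi-smooth closed immersion $Z\to X$,
- an $S$-morphism $g\colon Z\to Y$,
- an isomorphism $N_Z\simeq g^*E$.

The next result is an equivariant, level zero form of [EHKSY, Remark 2.2.2 and Corollary 2.4.4]. The second half of its proof is modeled on the gluing theorem of [MV] and [Hoy17].

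**Proposition 4.2.1.** *Taking zero loci defines a motivic equivalence $E/(E-0)\to\mathcal Z(Y,E)$.*

*Proof.* Let $\mathcal Z'$ be the variant of $\mathcal Z(Y,E)$ in which $g$ is defined on all of $X$. It contains $Y$ as the locus where $Z=\varnothing$. It suffices to show that
$$E\sqcup_{E-0}Y\to\mathcal Z'\qquad\text{and}\qquad\mathcal Z'/Y\to\mathcal Z(Y,E)$$
are motivic equivalences. By Lemma A.1(iv), we may pull each map back along a point of its target over an affine scheme $X$. Put $U=X-Z$. For $X'\to X$ in $\mathrm{Sm}_S$, put $Z'=Z\times_XX'$.

*The first map.* Its pullback is $\Psi\sqcup_{\Psi_U}U\to X$. A point of $\Psi(X')$ consists of a section $e$ of $g^*E$, an $X'$-equivalence $Z'\to e^{-1}(0)$, and an identification of the induced map of normal bundles with the given one. Define $\overline\Psi\supset\Psi$ by allowing any $X'$-morphism $Z'\to e^{-1}(0)$.

Let $\mathcal E$ be the sheaf of linear forms on $g^*E$, let $\mathcal I$ be the fiber of $\mathcal O_X\to\mathcal O_Z$, and let $\mathcal N$ be the conormal sheaf of $Z$. Then $\overline\Psi$ is the presheaf of lifts of the given map $\mathcal E\to\mathcal N$ along the Hurewicz map $\mathcal I\to\mathcal N$.

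The Hurewicz map is surjective on $\pi_0$ [SAG, Proposition 25.3.6.1], so a lift exists over $X$. Choosing one identifies $\overline\Psi$ with the presheaf of sections of a quasi-coherent complex. By scaling, $\overline\Psi\to X$ and $\overline\Psi_U\to U$ are $\mathbf A^1$-equivalences.

For any point of $\overline\Psi(X')$, the closed immersion $Z'\to e^{-1}(0)$ is étale, since it is an isomorphism on normal bundles. So $e^{-1}(0)=Z'\sqcup Z''$, and the point lies in $\Psi$ exactly over $X'-Z''$. Thus $\Psi$ and $\overline\Psi_U$ form an open cover of $\overline\Psi$, and $\Psi\sqcup_{\Psi_U}\overline\Psi_U\to\overline\Psi$ is a motivic equivalence. This proves the claim for the first map.

*The second map.* Let $Q$ be a smooth $X$-scheme with a section $g$ over $Z$. Let $\Theta(Q)$ be the presheaf of extensions of $g$ to sections of $Q$, and put
$$\Xi(Q)=\Theta(Q)\sqcup_{\Theta(Q)_U}U.$$
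We must show that $\Xi(Q)\to X$ is a motivic equivalence for $Q=X\times_SY$. We use two observations.

(a) The claim holds for $Q=V\times X$. Indeed, $g$ extends to $X$, so $\Theta(Q)\to X$ and $\Theta(Q)_U\to U$ are contracted by scaling.

(b) Let $Q'\to Q$ be an affine étale morphism with a lift of $g$. Then $\Xi(Q')\to\Xi(Q)$ is a motivic equivalence. To see this, pull $\Theta(Q')\to\Theta(Q)$ back along a point over $X'$. The result is the open subscheme of $X'\times_QQ'$ obtained by deleting, over $Z'$, the complement of the given section. It is étale over $X'$ and an isomorphism over $Z'$, so it forms a Nisnevich square with $X'-Z'$. Now use universality of colimits.

The scheme $Q=X\times_SY$ is a subscheme of the affine scheme $X\times Y$, in which $g(Z)$ is closed. By Lemma A.1(ii) and (b), we may assume that $Q$ is affine.

Embed $Q$ in some $V\times X$ and split the surjection from $V\times Q$ onto the normal bundle $N$. The addition map $N\to V\times X$ is étale on an affine neighborhood $Q'$ of the zero section. By (a) and (b), the claim holds for $Q'$. It then holds for $Q$, which is a retract of $Q'$. ∎

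### 4.3. Reconstruction of motivic spectra

**Theorem 4.3.1.** *For every $S$ and every admissible $\mathcal P$, the functor $\gamma^*\colon\mathbf{SH}(S)\to\mathcal D^{\mathcal P}_K(S)$ is an equivalence.*

*Proof.* By Corollary 4.1.3, we may take $\mathcal P=\mathrm{cl}$.

We first give a formula for $\gamma_*L$. For $F\in\mathcal H(S)$, let $F_n$ be the presheaf on $\mathrm{Sm}_S$ underlying $F\langle V_{\le n}\rangle$. The maps $\tau_{V_{n+1}}$ give bonding maps $T^{V_{n+1}}\wedge F_n\to F_{n+1}$. Let
$$\Phi(F)=\operatorname*{colim}_n\Sigma^{-V_{\le n}}\Sigma^\infty F_n\in\mathbf{SH}(S)$$
be the associated motivic spectrum.

The functor $\Phi$ preserves colimits. It kills negligible objects, since for these all sufficiently long composites of bonding maps are null. If $F$ is Bass, then $(F_n)$ is the $\Omega$-spectrum $\gamma_*F$. By Proposition 2.2.3(ii), we conclude that $\Phi\simeq\gamma_*L$. In particular, $\gamma_*$ preserves colimits.

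By Corollary 3.2.2 and Proposition 3.4.1, the image of $\gamma^*$ generates $\mathcal D_K(S)$. Both adjoints commute with $\Sigma^{\pm V}$. So it remains to show that the unit $\Sigma^\infty Y_+\to\Phi(h(Y))$ is an equivalence for affine $Y$.

Let $\mathrm{sVect}$ be the colimit of
$$\mathrm{Vect}\xrightarrow{\oplus V_1}\mathrm{Vect}\xrightarrow{\oplus V_2}\cdots.$$
Let $\mathrm{St}_n$ be the fiber over $0$ of the $n$th map $\mathrm{Vect}\to\mathrm{sVect}$, which sends $E$ to $E-V_{\le n}$. It is the colimit over $m$ of the smooth affine schemes of linear maps $V_{n+1}\oplus\dots\oplus V_m\to V_{\le m}$ equipped with a retraction. It carries a tautological bundle $E$. We have maps
$$Y_+\wedge E/(E-0)\longrightarrow\mathcal Z(Y\times\mathrm{St}_n,E)\longrightarrow h(Y\langle V_{\le n}\rangle)|_{\mathrm{Sm}_S}.$$

The first map is a motivic equivalence by Proposition 4.2.1. The second is a map over the presheaf of pairs $(Z\to X,\ Z\to Y)$. On fibers, it sends paths from $N_Z-V_{\le n}$ to $0$ in $\mathrm{sVect}(Z)$ to such paths in $K(Z)$. It is a motivic equivalence by Lemmas A.2(ii) and A.1(iv).

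Under these equivalences, the bonding maps are induced by the maps $\mathrm{St}_n\to\mathrm{St}_{n+1}$ sending $E$ to $E\oplus V_{n+1}$. Hence
$$\Phi(h(Y))\simeq\Sigma^\infty Y_+\otimes\operatorname*{colim}_n\mathrm{Th}_{\mathrm{St}_n}(E-V_{\le n}),$$
and the unit is induced by the base points $V_{\le n}\in\mathrm{St}_n$.

The formation of Thom spectra preserves colimits of presheaves over $K$. Finally, $\operatorname{colim}_n\mathrm{St}_n$ is a fiber of the identity of $\mathrm{sVect}$, so it is contractible. The unit is therefore an equivalence. ∎

### 4.4. Thom spectra of arbitrary rank

**Definition 4.4.1.** A *tangential structure* is a map $\beta\colon B\to K$ of presheaves on $\mathrm{dSch}_S$, where $B$ takes finite sums to products. It is *smooth on affines* if the restriction of $B$ to affine derived schemes is a colimit of affine objects of $\mathrm{Sm}_S$. As in [BH, §16], its Thom spectrum is
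$$M\beta=\operatorname*{colim}_{Y\in\mathrm{Sm}_S\text{ affine},\ b\in B(Y)}\mathrm{Th}_Y(\beta(b)).$$

Let $K^{(q)}\subset K$ be the part of rank $q$. It is smooth on affines over $k$ by Lemma A.2(iii). For $G=1$, so are the structures defining MSL and MSp [EHKSY, Appendix A].

On affine derived schemes, every $Y\in\mathrm{Sm}_S$ is the colimit of the Čech nerve of a Jouanolou device. Hence the product of $Y$ with any of these structures is smooth on affines over $S$. If $S$ is ample, we may take $Y=S$.

**Theorem 4.4.2.** *Let $\beta$ be smooth on affines and $\mathcal P$ admissible. Then $\gamma^*M\beta\simeq Lh^{\mathcal P}(\beta)$. Consequently, for every $X\in\mathrm{Sm}_S$,*
$$\mathrm{map}(\Sigma^\infty X_+,M\beta)\simeq\operatorname*{colim}_n\ \underline{\mathrm{Hom}}\big(T_n,\ |\Sigma^\infty h^{\mathcal P}(\beta+V_{\le n})(\Delta^\bullet\times-)|\big)(X).$$
*For $\mathcal P=\mathrm{fin}$ or $\mathrm{proj}$, one may replace $\Sigma^\infty$ on the right by group completion with respect to disjoint union.*

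*Proof.* By Proposition 3.4.1, we have $\gamma^*M\beta\simeq L\operatorname{colim}h(Y\langle\beta(b)\rangle)$, where the colimit runs over smooth affine $Y$. For $\mathcal P=\mathrm{cl}$, this colimit agrees with $h(\beta)$ on affine schemes, because their closed subschemes are affine. Corollary 3.2.2(i) and Theorem 4.1.1 then give the first claim. The formula follows from Theorem 4.3.1 and Proposition 2.2.3(i).

For $\mathcal P=\mathrm{fin}$ or $\mathrm{proj}$, the ∞-category $\mathcal C(S)$ is semiadditive. So product-preserving presheaves of spaces on it lift uniquely to presheaves of $\mathcal E_\infty$-spaces. Both $h(\beta)$ and any Bass presheaf $F$ preserve finite products, the latter by Proposition 3.2.3. Hence
$$\mathrm{Maps}(h(\beta)^{\mathrm{gp}},F)\simeq\mathrm{Maps}(h(\beta),\Omega^\infty F)\simeq\mathrm{Maps}(\Sigma^\infty h(\beta),F).$$
The two presheaves of spectra therefore have the same localization. ∎

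**Corollary 4.4.3.** *Let $G=1$ and let $X$ be ample. For every $q\in\mathbf Z$,*
$$\mathrm{map}_{\mathbf{SH}(X)}(\mathbf 1,\Sigma^q_{\mathbf T}\mathrm{MGL})\simeq\operatorname*{colim}_n\ \Omega^n\,\mathrm{Cob}^{q+n}(X_+\wedge\mathbf G_m^{\wedge n}),$$
*where $\mathrm{Cob}$ is formed with either projective or finite morphisms.*

*Proof.* Take $S=X$ and $B=K^{(q)}$. Then $M\beta=\Sigma^q_{\mathbf T}\mathrm{MGL}$ by [BH, Theorem 16.13], and $T_n$ is $\mathbf A^1$-equivalent to $S^n\wedge\mathbf G_m^{\wedge n}$. ∎

## 5. Modules over algebraic cobordism

We prove Theorem A in §5.1 and §5.2. In §5.3 we show that two of its hypotheses cannot be dropped.

### 5.1. Modules over MGL

Let $\mathrm{MGL}\in\mathbf{SH}(k)$ be the Thom spectrum of $K^{(0)}$. It is an $\mathcal E_\infty$-ring, being the colimit of a symmetric monoidal functor. For $G=1$ it is Voevodsky's spectrum [BH, Theorem 16.13]. The definition for stacks is due to Khan and Ravi [KR]. We also write MGL for its pullback to $S$.

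**Theorem 5.1.1.** *For every $S$ and every admissible $\mathcal P$, there is an equivalence*
$$\mathrm{Mod}_{\mathrm{MGL}}(\mathbf{SH}(S))\simeq\mathcal D^{\mathcal P}_{\mathbf Z}(S)$$
*that identifies the forgetful functor with $\gamma_*$. It is symmetric monoidal if $S$ is ample.*

*Proof.* Taking ranks induces an adjunction
$$u_!\colon\mathbf{SH}(S)\simeq\mathcal D_K(S)\rightleftarrows\mathcal D_{\mathbf Z}(S):u^*.$$
The functor $u^*$ is conservative, preserves colimits, and commutes with $L$.

Consider the pairs $(Y,\xi)$ with $Y\in\mathrm{Sm}_k$ affine and $\xi\in K^{(0)}(Y)$. By Proposition 3.4.1, the symmetric monoidal functor $(Y,\xi)\mapsto u_!\mathrm{Th}_Y(\xi)$ is $(Y,\xi)\mapsto Y$. The projections $Y\to\operatorname{Spec}k$ therefore define an $\mathcal E_\infty$-map $u_!\mathrm{MGL}\to\mathbf 1$. This lifts the adjunction to
$$\mathrm{Mod}_{\mathrm{MGL}}(\mathbf{SH}(S))\rightleftarrows\mathcal D_{\mathbf Z}(S).$$
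The left adjoint is $E\mapsto u_!E\otimes_{u_!\mathrm{MGL}}\mathbf 1$, and it is symmetric monoidal for ample $S$. The right adjoint is conservative and preserves colimits.

It therefore suffices to check that the unit is an equivalence on $\mathrm{MGL}\otimes\Sigma^\infty X_+$ for affine $X\in\mathrm{Sm}_S$. This unit is obtained by applying $L$ to the map
$$\operatorname*{colim}_{(Y,\xi)}h_K((X\times Y)\langle\xi\rangle)\longrightarrow u^*h_{\mathbf Z}(X).$$
A lift of a K-theory class to $K^{(0)}$ is just the condition that its rank be zero. So the target is $h_K(\beta)$ for the projection $\beta\colon X\times K^{(0)}\to K$.

For $\mathcal P=\mathrm{cl}$, the map is an equivalence on affine schemes by Lemma A.2(iii), and hence an $L$-equivalence. The general case follows from Theorem 4.1.1. ∎

### 5.2. Projective transfers

In the following statement, each square or bundle may be twisted by any class in $\Lambda$ of its base.

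**Theorem 5.2.1.** *For $F\in\mathcal H^{\mathrm{proj}}_\Lambda(S)$, the following are equivalent:*

1. *$F$ is a Bass presheaf;*
2. *$F$ satisfies Nisnevich excision and inverts affine bundles;*
3. *$F$ satisfies Zariski excision and inverts affine bundles.*

*If $G=1$, the condition on affine bundles may be omitted.*

*Proof.* Section 3 shows that (1) implies (2), and (2) clearly implies (3).

Assume (3). Let $V=V_i$ and $P=\mathbf P(V\oplus\mathbf A^1)$. Put $I'=(P/(P-0))\langle-T_P\rangle$, where $T_P$ is the tangent bundle. The map $t_V$ factors as $I_V\to I'\to\mathbf 1$.

The first arrow becomes invertible after applying $\underline{\mathrm{Hom}}(-,F)$. This uses excision for $P=V\cup(P-0)$ and invariance for $Q_V\to V-0$. The latter map is an isomorphism when $V=\mathbf A^1$.

The second arrow has a section, given by the correspondence $\operatorname{Spec}k\leftarrow P=P$. So $F\to\underline{\mathrm{Hom}}(I_V,F)$ has a retraction.

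Condition (3) is inherited by $\underline{\mathrm{Hom}}(A,F)$ for every $A\in\mathcal H(k)$. Put $F'=\underline{\mathrm{Hom}}(C_V,F)$. By what we just proved, $F'\to\underline{\mathrm{Hom}}(I_V^{\otimes2},F')$ has a retraction. This map is null by Lemma 2.2.2. Hence $F'=0$, and $F$ is Bass. ∎

### 5.3. Two counterexamples

Let $G=1$ and $S=\mathbf A^1_{\mathbf Q}$.

**Example 5.3.1** (finite syntomic transfers do not suffice). For $Y\in\mathrm{Sm}_S$, let $Y^\dagger$ be the union of the components of $Y$ whose image in $S$ contains both $0$ and $1$.

Each component of a finite syntomic $X$-scheme surjects onto a component of $X$. So if $X=X^\dagger$, every finite syntomic correspondence from $X$ to $Y$ lands in $Y^\dagger$. Thus $(-)^\dagger$ is a coreflection on the category of finite syntomic correspondences. It commutes with products with $\mathbf A^1$, $\mathbf G_m$ and $\mathbf P^1$.

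Precompose MGL with this functor. The result is an $\mathbf A^1$-invariant $\Omega$-spectrum with finite syntomic transfers, with respect to both $\mathbf A^1/\mathbf G_m$ and $\mathbf P^1$. It vanishes on $S-0$, on $S-1$ and on their intersection, but not on $S$. So it fails Zariski descent.

**Example 5.3.2** (non-separated schemes). Enlarge $\mathcal C^{\mathrm{cl}}_{\mathbf Z}(S)$ to include all smooth $S$-schemes of finite type. Proposition 2.2.3 remains valid. Let $F=Lh(\mathbf G_m)$, where $\mathbf G_m\subset S$. By Theorem 5.1.1 and the gluing theorem of [MV],
$$F(S)\simeq\operatorname{fib}\big(\mathrm{MGL}(\mathbf A^1_{\mathbf Q})\to\mathrm{MGL}(\mathbf Q)\big)=0,\qquad F(\mathbf G_m)\simeq\mathrm{MGL}(\mathbf G_m)\ne0 .$$

Let $Y\to S$ be the line with doubled origin. For any smooth $\mathbf Q$-scheme $X$, the schemes $Y\times X$ and $S\times X$ have the same closed derived subschemes lying over $\mathbf G_m$. The formula for $L$ gives $F(Y)\simeq F(S)=0$. So the Bass presheaf $F$ fails descent for the cover $Y=S\cup_{\mathbf G_m}S$.

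## Appendix A. Affine schemes with a linearly reductive action

The facts below are standard; compare [Hoy17, §§2–3] and [EHKSY, §2.4 and Appendix A]. We include proofs in the generality used above.

**Lemma A.1.**

(i) *On an affine derived scheme $X$, the functor of invariant global sections is t-exact. Surjections of vector bundles split, and affine bundles have sections. Every vector bundle is a summand of some $V_{\le n}\times X$. Every affine $X$-scheme of finite type admits a closed immersion into some $V_{\le n}\times X$.*

(ii) *Given two disjoint closed subsets of an affine scheme $X$, some function is $0$ on one and $1$ on the other. Consequently, if $Q\subset X$ is a subscheme and $Z\subset Q$ is closed in $X$, then $Z$ has an affine open neighborhood in $Q$.*

(iii) *An ample scheme $Y$ admits an affine morphism to some $\mathbf P(V)$, and it admits a Jouanolou device.*

(iv) *A map of presheaves on $\mathrm{Sm}_S$ that is an equivalence on affine schemes is a motivic equivalence. A map over a presheaf $F$ is a motivic equivalence if its pullback along every $X\to F$ with $X$ affine is one.*

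*Proof.* (i) Exactness follows from linear reductivity. It implies that vector bundles are projective among connective modules. The remaining claims follow because the $V_i$, and hence their duals, generate all $G$-modules.

(ii) The two subsets are defined by invariant ideals $\mathfrak a$ and $\mathfrak b$ [Hoy17, Lemma 2.1]. Exactness gives $1\in\mathfrak a^G+\mathfrak b^G$. For the second claim, apply this to $Z$ and $\overline Q-Q$.

(iii) Let $A$ be the graded ring of all sections of powers of an ample line bundle $\mathcal M$. Then $Y$ is open in $\operatorname{Proj}A$. Choose an invariant homogeneous ideal $\mathfrak a\subset A_+$ defining its complement.

By quasi-compactness, there are a degree $d$ and a map $V^\vee\to\mathfrak a_d$ whose image generates $\mathcal M^d$. The resulting morphism $Y\to\mathbf P(V)$ is affine, because the preimage of $D_+(s)$ is $D_+(s)\subset\operatorname{Proj}A$ for every linear form $s$. Pulling back the scheme of rank one idempotents of $V$ gives a Jouanolou device.

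(iv) On affine schemes, $Y$ is the colimit of the Čech nerve $J^\bullet$ of a Jouanolou device. Every motivic space $E$ satisfies $E(Y)\simeq\lim E(J^\bullet)$, so it is right Kan extended from affine schemes. This gives the first claim. The second follows by universality of colimits, since $F$ agrees on affine schemes with the colimit of the affine schemes mapping to it. ∎

**Lemma A.2.** *Let $Z$ be an affine derived scheme.*

(i) *$K(Z)\simeq\mathrm{Vect}(Z)^{\mathrm{gp}}$.*

(ii) *For $a,b\in\mathrm{sVect}(Z)$, the map*
$$|\mathrm{Paths}_{\mathrm{sVect}(Z\times\Delta^\bullet)}(a,b)|\to|\mathrm{Paths}_{K(Z\times\Delta^\bullet)}(a,b)|$$
*is an equivalence.*

(iii) *On affine derived schemes, $K$ and $K^{(q)}$ are left Kan extended from smooth affine $k$-schemes.*

*Proof.* (i) By Lemma A.1(i), $\mathrm{Perf}(Z)$ is the filtered colimit of the ∞-categories of perfect modules over the connective rings $\mathrm{End}(V_{\le n}\otimes\mathcal O_Z)$. The K-theory space of a connective ring is the group completion of its finitely generated projective modules [EKMM, VI.7].

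(ii) Every vector bundle on an affine derived scheme is a summand of some $V_{n+1}\oplus\dots\oplus V_m$, for any given $n$. So the group completion theorem [RW, Theorem 1.1] shows that $\mathrm{sVect}\to K$ is acyclic on affine derived schemes. In particular it is bijective on $\pi_0$. Thus either both sides are empty, or we may assume that $a=b$.

Restrict to the components of $a$ and take geometric realizations. The resulting map is acyclic. The fundamental group of its source is a quotient of $\pi_1(\mathrm{sVect}(Z),a)$ in which elementary automorphisms vanish. By Whitehead's lemma it is abelian, so the map is an equivalence. Finally, loop spaces commute with realizations of connected spaces.

(iii) The scheme of idempotents of $V_{\le n}$ is smooth and affine. On affine derived schemes, these schemes jointly surject onto $\mathrm{Vect}$. Their fiber products over $\mathrm{Vect}$ are schemes of isomorphisms of vector bundles, so they are again smooth and affine. Hence $\mathrm{Vect}$ is a colimit of smooth affine schemes, that is, it is left Kan extended from them.

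This Kan extension is computed by sifted colimits, so it commutes with group completion. This proves the claim for $K$. For $K^{(q)}$, pull a presentation of $K$ back along the open and closed inclusion $K^{(q)}\subset K$. ∎
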